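\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[linktocpage]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\CM}{CM}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cok}{coker}
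\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Kos}{Kos}
\DeclareMathOperator{\md}{mod}
\DeclareMathOperator{\id}{id}

\begin{document}

\title[Wild singularities of dimension at least four]{Cohen-Macaulay singularities of dimension at least four are wild or hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the representation type of maximal Cohen-Macaulay modules over complete Cohen-Macaulay local $\C$-algebras of higher dimension. We prove that in dimension at least four every such ring which is not wild is a hypersurface, and in fact an iterated suspension of a surface singularity. The ring is not assumed to be Gorenstein, graded or reduced, and the singularity need not be isolated. The bound on the dimension is sharp.

We also show that a three-dimensional ring which is not wild has minimal multiplicity. As an application, we obtain the complete list of tame isolated singularities of dimension at least four.
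\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $(R,\m)$ be a complete Cohen-Macaulay local $\C$-algebra with residue field $\C$, and let $\CM(R)$ be its category of \textbf{maximal Cohen-Macaulay modules}. A basic problem is to decide for which $R$ the objects of $\CM(R)$ can be classified. Roughly speaking, $R$ is \textbf{tame} if the indecomposable objects depend on at most one continuous parameter, and \textbf{wild} if their classification contains that of pairs of matrices up to simultaneous conjugation (Definition \ref{def:wild}). We count finite and countable representation type as tame.

Dimension two has many tame singularities. Log canonical surface singularities are tame by work of Kahn \cite{Ka} and Drozd-Greuel-Kashuba \cite{DGK}, and degenerate cusps are tame by Burban-Drozd \cite{BD}. For the degenerate cusp $xyz=0$, Cho-Jeong-Kim-Rho \cite{CJKR} and Cho-Rho \cite{CR} gave a geometric reason: under mirror symmetry, the band-type modules are closed geodesics with local systems on a pair of pants.

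It is natural to ask for tame singularities of higher dimension. Kn\"orrer's theorem \cite{Kn} produces some for free, by adding squares of new variables to the equation of a tame hypersurface. This operation is called \textbf{suspension}. In dimension three there are genuinely new examples, which are not Gorenstein \cite{AR,FM}. We prove that from dimension four on there are none.

\begin{thm}\label{thm:main}
Let $d=\dim R\ge4$. If $R$ is not a hypersurface, then $R$ is wild. More precisely, if $R$ is not wild, then
\begin{equation}\label{eq:susp}
R\cong\C[[y_1,y_2,y_3,w_1,\dots,w_{d-2}]]\big/\big(g(y_1,y_2,y_3)+w_1^2+\dots+w_{d-2}^2\big)
\end{equation}
for a power series $g$ of order at most three.
\end{thm}

By Kn\"orrer periodicity, the stable category of the ring \eqref{eq:susp} is the homotopy category of matrix factorizations of $g$ or of $g+w^2$. Thus every tame category $\CM(R)$ in dimension at least four comes from a surface.

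Write $n$ for the embedding dimension of $R$, $c=n-d$ for its codimension and $e$ for its multiplicity. One always has $e\ge c+1$, and $R$ has \textbf{minimal multiplicity} if equality holds. Part of the proof works in dimension three.

\begin{thm}\label{thm:three}
Let $d=3$. If $R$ is not wild, then it has minimal multiplicity. If moreover $R$ is Gorenstein, then it has the form \eqref{eq:susp}.
\end{thm}

\medskip\noindent\textbf{Applications.}
Combined with known results on surfaces, Theorem \ref{thm:main} determines the tame isolated singularities of dimension at least four. They are the regular ring, the simple hypersurfaces and the hypersurfaces $T_{pqr}$ (Corollary \ref{cor:isolated}). It also shows that in these dimensions finite, countable or bounded representation type forces $R$ to be a hypersurface (Corollary \ref{cor:small}).

\medskip\noindent\textbf{Relation with other results on wildness.}
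Conjectures on the wildness of surface and hypersurface singularities are stated in \cite{DGK} and \cite[\S14]{Dr03}. Hypersurfaces of dimension at least two and multiplicity at least four are wild \cite{Bo,CL}, and Bondarenko also treated multiplicity three in dimension at least three (see the account in \cite{DT}). Fern\'andez de Bobadilla and Romano-Vel\'azquez \cite{FR} found families of unbounded dimension on all normal Gorenstein surface singularities which are not log canonical. Herzog \cite{He} proved that Gorenstein rings of finite type are hypersurfaces.

The closest results concern graded modules over standard graded rings. Eisenbud-Herzog \cite{EH} classified the rings of finite type, and Drozd-Tovpyha \cite{DT} proved wildness for many complete intersections. Faenzi and Pons-Llopis \cite{FP} determined the type of all reduced arithmetically Cohen-Macaulay schemes. The classifications in \cite{EH,FP} use the geometry of varieties of minimal or almost minimal degree.

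They do not carry over to local rings by passing to the tangent cone. The tangent cone may be non-reduced or fail to be Cohen-Macaulay, and its modules need not lift. Indeed, the tame ring \eqref{eq:susp} with $g=y_1y_2y_3$ can have a wild tangent cone. We therefore use only constructions which make sense over $R$ itself.

We borrow from \cite{FP} the idea of taking syzygies of Ulrich modules on linear sections, and that of extending one Ulrich module by another. We also use maximal Cohen-Macaulay approximations \cite{AB}, the trace of the canonical module (cf.\ \cite{HHS}) and the blow-up of a one-dimensional ring \cite{Li}.

\medskip\noindent\textbf{The remaining cases.}
The bound $d\ge4$ cannot be improved, since the cones over the Veronese surface and the cubic scroll have finite type \cite{AR}. We do not decide which three-dimensional rings of minimal multiplicity are tame, nor which non-isolated surface singularities $g=0$ are tame.

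\subsection{Proof of main theorem}
In this subsection, we deduce Theorems \ref{thm:main} and \ref{thm:three} from three results in the body of the paper. Each of them is proved by constructing a family of modules with at least two parameters and applying the criterion of Section \ref{sec:criterion}.

\medskip\noindent\textbf{I. Non-minimal multiplicity.}
We take syzygies of the blow-up of a moving curve section, and recover the tangent direction of the curve from maps to the canonical module.

\begin{thm}[Section \ref{sec:nonmin}]\label{thm:nonmin}
If $d\ge3$ and $e>c+1$, then $R$ is wild.
\end{thm}

\noindent\textbf{II. Minimal multiplicity.}
We build two families from the canonical module. If the first does not prove wildness, then the tangent cone is a cone of a very special kind, and the second family applies.

\begin{thm}[Section \ref{sec:min}]\label{thm:min}
If $d\ge4$, $e=c+1$ and $c\ge2$, then $R$ is wild.
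\end{thm}

\noindent\textbf{III. Double points.}
Here we use Koszul matrix factorizations.

\begin{prop}[Section \ref{sec:double}]\label{prop:double}
Let $R$ be the hypersurface $g(y_1,\dots,y_r)+w_1^2+\dots+w_q^2=0$ with $g\in(y)^3$. If $r\ge4$, or if $r=3$ and $g\in(y)^4$, then $R$ is wild.
\end{prop}

Now let $R$ be a ring which is not wild, with $d\ge3$. By Theorem \ref{thm:nonmin} it has minimal multiplicity. Then $c\le1$ if $d\ge4$, by Theorem \ref{thm:min}. The same holds if $R$ is Gorenstein, because a singular ring of minimal multiplicity has Cohen-Macaulay type $c$. So in both cases $R$ is regular or a double point. The regular ring is \eqref{eq:susp} with $g=y_1$. For a double point, the splitting lemma gives an equation as in Proposition \ref{prop:double}. Hence $r\le2$, or $r=3$ and $g$ has order three. Absorbing $3-r$ squares into $g$ gives \eqref{eq:susp}. This proves Theorems \ref{thm:main} and \ref{thm:three}.

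\section{A Criterion for Wildness}\label{sec:criterion}

In this section, we fix our notion of a family of modules (\S\ref{sec:families}). We then show that a family is wild as soon as homomorphisms between its members respect the parameters on one non-zero piece (\S\ref{sec:detectors}).

\subsection{Families of modules}\label{sec:families}

\begin{defn}\label{def:wild}
The ring $R$ is \textbf{wild} if there is an exact $\C$-linear functor from finite-dimensional $\C\langle a,b\rangle$-modules to $\CM(R)$ which preserves indecomposability and sends non-isomorphic modules to non-isomorphic ones.
\end{defn}

All the functors we construct are given by tensoring with a finitely generated bimodule.

Choose generators $\x=(x_1,\dots,x_d)$ of a minimal reduction of $\m$, and put $P=\C[[\x]]$. A finitely generated $R$-module is maximal Cohen-Macaulay exactly when it is free over $P$. The canonical module is $\omega_R=\Hom_P(R,P)$.

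For a smooth connected affine variety $S=\Spec\Gamma$, put $R_\Gamma=R\otimes_P\Gamma[[\x]]$. A \textbf{family} over $S$ is a finitely generated $R_\Gamma$-module $\cM$ which is projective over $\Gamma[[\x]]$. For a closed point $s\in S$, let $\md_s\Gamma$ be the category of finite-dimensional $\Gamma$-modules supported at $s$. We get an exact functor
$$
\md_s\Gamma\to\CM(R),\qquad V\mapsto\cM_V:=\cM\otimes_\Gamma V.
$$
We use the subscript $V$ in the same way for other objects over $\Gamma$.

To \textbf{shrink} $S$ means to replace it by a non-empty connected affine \'etale $S$-scheme. This does not change the categories $\md_s\Gamma$. After shrinking, kernels, images, cokernels and $\Hom$ commute with $-\otimes_\Gamma V$ (Appendix \ref{sec:app}). We use this freely.

\subsection{Detectors}\label{sec:detectors}

\begin{defn}
Let $\cM$ be a family and $\cE=\End_{R_\Gamma}(\cM)$. A \textbf{detector} for $\cM$ consists of the following:
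\begin{itemize}
\item a non-zero free $\Gamma$-module $\cK$ of finite rank,
\item a $\Gamma$-algebra homomorphism $\chi:\cE\to\End_\Gamma(\cK)$ vanishing on $\m\cE$,
\item for all $s\in S$ and $V,V'\in\md_s\Gamma$, linear maps
$$
\sigma:\Hom_R(\cM_V,\cM_{V'})\to\Hom_\Gamma(\cK_V,\cK_{V'})
$$
compatible with composition, such that $\sigma(a\otimes f)=\chi(a)\otimes f$ for $a\in\cE$ and $f\in\Hom_\Gamma(V,V')$.
\end{itemize}
\end{defn}

A detector persists under shrinking. In practice, $\cK_V$ is obtained from the $R$-module $\cM_V$ by functorial operations which can also be applied to $\cM$, and this defines both $\sigma$ and $\chi$. The point to be checked is that the maps $\sigma(g)$ are $\Gamma$-linear. For this it is enough that they commute with functions giving local coordinates at $s$.

\begin{prop}\label{prop:criterion}
If a family over a variety $S$ of dimension at least two has a detector, then $R$ is wild.
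\end{prop}

\begin{proof}
The algebra $\bar\cE=\cE/(\x)\cE$ is finite over $\Gamma$. After shrinking, it has a complete set of orthogonal idempotents which stay primitive over an algebraic closure of the fraction field of $\Gamma$. They lift to $\cE$, since $\cE$ is $(\x)$-adically complete. One of them has non-zero image under $\chi$, and we replace $\cM$ and $\cK$ by its images. Shrinking again, we may assume the following:
\begin{itemize}
\item $\bar\cE=\Gamma\oplus\mathcal J$ for a nilpotent ideal $\mathcal J$;
\item $\cK$ and $\cM/(\x)\cM$ have bases in which $\mathcal J$ acts by strictly upper triangular matrices;
\item $\Hom_{R_\Gamma}(\cM,\cM_V)=\cE\otimes_\Gamma V$ for all $V$.
\end{itemize}
Fix $s\in S$. If $\cM_V\cong\cM_{V'}$, then $\cK_V\cong\cK_{V'}$, and so $V\cong V'$ by the Krull-Schmidt theorem.

Let $V$ be indecomposable and let $g\in\End_R(\cM_V)$ be an idempotent. Choose a local Artinian quotient $\Lambda$ of $\Gamma$ through which $\Gamma$ acts on $V$, and dual bases $v_i,v_i^*$ of $V,V^*$. Define $\Gamma$-linear maps
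$$
\alpha_i:\Lambda\to V,\quad \gamma\mapsto\gamma v_i,\qquad
\beta_i:V\to\Lambda^*,\quad v\mapsto\big(\gamma\mapsto v_i^*(\gamma v)\big).
$$
For a $\C$-linear endomorphism $\phi$ of $V$, we have $\big(\sum_i\beta_i\phi\alpha_i(1)\big)(1)=\tr\phi$. The map
$$
\tau(g)=\sum_i(1\otimes\beta_i)\,g\,(1\otimes\alpha_i):\cM_\Lambda\to\cM_{\Lambda^*}
$$
is $\Gamma$-linear, because $\sum v_i^*\otimes\gamma v_i=\sum\gamma v_i^*\otimes v_i$. Hence $\tau(g)=\sum a_j\otimes f_j$ with $a_j\in\cE$ and $f_j\in\Hom_\Gamma(\Lambda,\Lambda^*)$.

Write $\sigma(g)$ and the reduction $\bar g$ of $g$ modulo $(\x)$ as matrices with entries in $\End_\C(V)$. Apply $\sigma$, and reduction modulo $(\x)$, to the two expressions for $\tau(g)$. We find that in both matrices the entries below the diagonal have trace zero, and all diagonal entries have one and the same trace $\theta$.

The entries of $\sigma(g)$ lie in the local ring $\End_\Gamma(V)$, where the trace is $\dim V$ times the residue. So modulo the radical, $\sigma(g)$ is an upper triangular idempotent with constant diagonal $\theta/\dim V$. Thus $\theta$ is $0$ or $\dim V$. The idempotent $\bar g$ then has trace zero or full trace, and $g$ is $0$ or $1$ by Nakayama's lemma. So $\cM_V$ is indecomposable.

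Finally, $\md_s\Gamma$ contains the finite-dimensional modules over $\C[a,b]/(a^2,ab^2,b^3)$. This algebra is wild by Drozd \cite{Dr72}, that is, it admits a functor as in Definition \ref{def:wild} into its module category.
\end{proof}

\section{Rings of Non-minimal Multiplicity}\label{sec:nonmin}

In this section we prove Theorem \ref{thm:nonmin}. We first attach a module and two functionals to the generic curve section (\S\ref{sec:curve}), and then use the functionals to construct a detector for a syzygy of the module (\S\ref{sec:linear}). Throughout, $e>c+1$, which means that $R/(\x)$ has a maximal ideal with non-zero square. Put
$$
m=d-1\ge2,\qquad z=x_d,\qquad l_i=x_i-s_iz\quad(1\le i\le m),
$$
where the $s_i$ are indeterminates.

\subsection{The generic curve section}\label{sec:curve}

\begin{lemma}\label{lem:curve}
There are an \'etale $\C[s_1,\dots,s_m]$-algebra $\Gamma$, a finitely generated $R_\Gamma$-module $\cN$, and $\C$-linear maps $\m/\m^2\to\Gamma$, $y\mapsto y(p)$, and $\lambda_0,\lambda_1:\omega_R\to\Gamma$ with the following properties.
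\begin{enumerate}
\item $z(p)=1$ and $x_i(p)=s_i$. If $y_i,y_i'\in\m$ and $\sum y_iy_i'\in\m^3$, then $\sum y_i(p)y_i'(p)=0$.
\item $\lambda_0(yw)=0$ and $\lambda_1(yw)=y(p)\lambda_0(w)$ for $y\in\m$, $w\in\omega_R$. Some $\lambda_0(w)$ is a unit.
\item $\cN$ is killed by the $l_i$ and is $\Gamma$-flat with Cohen-Macaulay fibres of dimension one.
\item The $\Gamma$-linear extension of $\lambda_1$ to $\omega_l:=\omega_R\otimes_RR_\Gamma/(l)$ vanishes on the image of every homomorphism $\cN\to\omega_l$.
\item The cokernel $\cK$ of the linear part of a minimal presentation of $\cN$, evaluated at $p$, is a non-zero free $\Gamma$-module.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $K$ be an algebraic closure of $\C(s_1,\dots,s_m)$, and put $D=(R\otimes_PK[[\x]])/(l)$. This is a one-dimensional Cohen-Macaulay ring in which $z$ generates a reduction of $\m D$. Its blow-up $D'=D[\m/z]$ is finite over $D$. We have $\m D'=zD'$, and $\m^jD=z^jD'$ for large $j$.

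Let $\mathfrak c=D:D'$ be the conductor. If $zD'\subseteq D$, then $\m D=zD'$ and $\m^2D=z\m D$, contrary to $e>c+1$. So $(zD'+\mathfrak c)/\mathfrak c$ is a non-zero $D'$-module of finite length. Choose $\xi\in D'$ such that $\eta=z\xi$ generates a simple submodule of it, with annihilator $\mathfrak n$. Then $\eta\notin D$, since otherwise $D'\eta=K\eta+\mathfrak n\eta\subseteq D$.

For $y\in\m$, let $y(p)\in D'/\mathfrak n=K$ be the class of $y/z$. Since $z\in\mathfrak n$, property (1) holds. Moreover
\begin{equation}\label{eq:xi}
y\eta\in\mathfrak c,\qquad y\xi=(y/z)\eta\equiv y(p)\eta\pmod{\mathfrak c}.
\end{equation}

The canonical module of $D$ is $\omega_D=\Hom_{K[[z]]}(D,K[[z]])$. Define $\res:\omega_D[1/z]\to K$ by taking the coefficient of $z^{-1}$ in $w(1)$. An element $\zeta\in D[1/z]$ satisfies $\res(\zeta\omega_D)=0$ exactly when $\zeta\in D$. Put
$$
\lambda_0(w)=\res(\eta w),\qquad\lambda_1(w)=\res(\xi w).
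$$
The identities in (2) follow from \eqref{eq:xi}, and $\lambda_0\ne0$ because $\eta\notin D$. The image of a $D$-linear map $D'\to\omega_D$ is stable under multiplication by $\xi$, so $\lambda_1$ vanishes on it. Also, if $\sum y_ib_i\in\m^2D'$ with $y_i\in\m$ and $b_i\in D'$, then $\sum(y_i/z)b_i\in zD'\subseteq\mathfrak n$. So $D'\to D'/\mathfrak n$ kills the linear relations of $D'$ evaluated at $p$.

The maps $\lambda_0,\lambda_1$ vanish on $\m^2\omega_R$, so all these data involve only finitely many elements of $K$. Choose an \'etale $\C[s_1,\dots,s_m]$-algebra $\Gamma\subset K$ containing them, and put $\cN=\m^j(R_\Gamma/(l))$. Over $K$ this module becomes $z^jD'\cong D'$. This gives (4) and the non-vanishing in (5). The remaining properties hold after shrinking.
\end{proof}

\subsection{The linear part of the resolution}\label{sec:linear}

After shrinking, $\cN$ has a free resolution $(\cF,\partial)$ over $R_\Gamma$ whose differentials $\partial_1,\dots,\partial_{m+1}$ have entries in $\m R_\Gamma$. The $m$-th syzygy
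$$
\cM=\cok(\cF_{m+1}\to\cF_m)
$$
is a family, since the fibres of $\cN$ have depth one.

Fix $s\in S$, and let $O$ be the local ring of $S$ at $s$. For an $R$-module $M$, we define two $O$-submodules of $\Hom_\C(M/\m M,O)$:
\begin{itemize}
\item $\mathcal Z(M)$ consists of all $\zeta$ such that $\sum y_i(p)\zeta(m_i)=0$ whenever $y_i\in\m$ and $\sum y_im_i\in\m^2M$;
\item $\mathcal I(M)$ is spanned by the maps $\lambda_1\circ\phi$ with $\phi\in\Hom_R(M,\m\omega_R)$.
\end{itemize}
Then $\Phi(M)=\mathcal Z(M)/(\mathcal Z(M)\cap\mathcal I(M))$ is a contravariant functor from $R$-modules to $O$-modules.

\begin{prop}\label{prop:Phi}
There is an isomorphism $\Phi(\cM_V)\cong\Ext^m_O(\cK_V,O)$, natural in $V\in\md_s\Gamma$.
\end{prop}

\begin{proof}
In degrees at most $m+1$, $F=\cF_V$ is a minimal free resolution of $\cN_V$. Put $\bar F=F/\m F$, and let $L_i=\bar F_i\otimes_\C O$ for $0\le i\le m+1$. The linear part of $\partial$, evaluated at $p$, makes $L$ a complex of free $O$-modules by Lemma \ref{lem:curve}(1). The ring $\Gamma$ acts on $L$ in two ways. We write $s_i$ for the action through $O$ and $s_i'$ for the action through $V$.

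Multiplication by $l_i$ is null-homotopic on $\cF$. Taking linear parts, we see that $s_i-s_i'$ kills $H_j(L)$ for $j\le m$. The $s_i$ are \'etale coordinates, so these homology modules have finite length and the two actions of $\Gamma$ on them agree. In particular, $H_0(L)=\cK_V$. As $O$ is regular of dimension $m$, we have $\Ext^i_O(H_j(L),O)=0$ for $i<m$ and $j\le m$. Therefore the dual complex $L^*=\Hom_O(L,O)$ has
$$
H^m(L^*)=\Ext^m_O(\cK_V,O).
$$
Its cocycles of degree $m$ form $\mathcal Z(\cM_V)$. It remains to show that $\mathcal Z(\cM_V)\cap\mathcal I(\cM_V)$ is the module of coboundaries.

For $f\in\Hom_R(F_{m-1},R)$ and $w\in\omega_R$, take $\phi=w\cdot(f\circ\partial)$. By Lemma \ref{lem:curve}(2), $\lambda_1\circ\phi$ is $\lambda_0(w)$ times the coboundary of $\bar f$. Hence all coboundaries lie in $\mathcal I(\cM_V)$.

For the converse, choose a chain map $\kappa:\Kos(l)\otimes\cF\to\cF$ which is the identity in degree zero, where $\Kos$ denotes the Koszul complex. It induces a chain map
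$$
\bar\kappa:\Kos(s-s')\otimes L_0\to L.
$$
The source is a free resolution of $\bar F_0$, viewed as an $O$-module through $V$, and $H_0(\bar\kappa)$ is surjective. The functor $\Ext^m_O(-,O)$ is exact on modules of finite length. So
$$
\bar\kappa^*:H^m(L^*)\to\Hom_\C(\bar F_0,O)/(s-s')=\Hom_\Gamma(\cF_0/\m\cF_0,V^*)
$$
is injective. The formula for $\bar\kappa^*$ makes sense on all cochains of degree $m$, and it suffices to show that it kills $\lambda_1\circ\phi$ for each $\phi:\cM_V\to\m\omega_R$.

By adjunction, $\phi$ is an $R_\Gamma$-linear map $\tilde\phi:\cF_m\to\omega_R\otimes_\C V^*$ with $\tilde\phi\partial=0$. Let $\theta$ be the top generator of $\Kos(l)$, and define
$$
\psi:\cF_0\to\omega_l\otimes_\Gamma V^*,\qquad f\mapsto\tilde\phi\kappa(\theta\otimes f)\bmod(l).
$$
For $f\in\cF_1$, the boundary of $\theta\otimes f$ is congruent to $\pm\theta\otimes\partial f$ modulo $(l)$. Hence $\psi$ factors through $\cN$. By base change, it lies in $\Hom(\cN,\omega_l)\otimes_\Gamma V^*$. Now $\bar\kappa^*(\lambda_1\circ\phi)=(\lambda_1\otimes1)\circ\psi$, which vanishes by Lemma \ref{lem:curve}(4).
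\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nonmin}]
By duality for modules of finite length, $\Ext^m_O(\Phi(\cM_V),O)=\cK_V$. So an $R$-linear map $g:\cM_V\to\cM_{V'}$ induces an $O$-linear map $\sigma(g):\cK_V\to\cK_{V'}$.

To define $\chi$, form the complex $L$ with $\cF$ in place of $\cF_V$, over the localization of $\Gamma\otimes_\C\Gamma$ along the diagonal. As above, $H^m(L^*)=\Hom_\Gamma(\cK,\Gamma)$. An endomorphism of $\cM$ preserves the cocycles of degree $m$. It also preserves the coboundaries, because it does so after every base change to a module $V$. Thus it acts on $\cK$, compatibly with $\sigma$, and elements of $\m\cE$ act by zero. We have a detector over a base of dimension $m\ge2$, and Proposition \ref{prop:criterion} applies.
\end{proof}

\section{Rings of Minimal Multiplicity}\label{sec:min}

In this section we prove Theorem \ref{thm:min}. We first construct two Ulrich modules from the canonical module (\S\ref{sec:ulrich}). They give a family attached to hyperplane sections (\S\ref{sec:hyper}) and a family attached to cones (\S\ref{sec:cones}). We then show that one of the two families always has a detector (\S\ref{sec:structure}). Throughout, $e=c+1$ and $c\ge2$.

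\subsection{Two Ulrich modules}\label{sec:ulrich}

Since $\m^2=(\x)\m$, the tangent cone is Cohen-Macaulay \cite{Sa}:
$$
G=\gr_\m R\cong\C[\x]\oplus\C[\x](-1)^c\qquad\text{as a $\C[\x]$-module}.
$$
Any linear system of parameters of $G$ lifts to a possible choice of $\x$. Normalize the canonical module $\omega$ of $G$ so that it is generated by $W=\omega_0$. Then $\dim W=c$ and $\omega\cong\C[\x]^c\oplus\C[\x](-1)$. Define $A$ and $B$ by the exact sequences
\begin{equation}\label{eq:AB}
0\to A(-1)\to G\otimes W\to\omega\to0,\qquad 0\to G\xrightarrow{\ 1\mapsto\id_W\ }\omega\otimes W^*\to B\to0,
\end{equation}
which are $\C[\x]$-dual to each other up to a shift. Both $A$ and $B$ are \textbf{Ulrich}, that is, free over $\C[\x]$ on generators of degree zero. We have $B_0=\End(W)/\C$. Covering $\omega\otimes W^*$ by $G\otimes W\otimes W^*$ gives
\begin{equation}\label{eq:syzB}
0\to A(-1)\otimes W^*\to G\otimes B_0\to B\to0.
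\end{equation}
All of this commutes with reduction modulo a regular sequence of linear forms.

These constructions lift to $R$, as follows. Consider $R$-modules with a $P$-basis whose elements are assigned integer degrees, such that $\m$ raises the resulting filtration, where $\deg x_i=1$. The ring $R$ is one of them. This structure passes to $P$-duals and to kernels of filtered maps which are surjective on $\gr$. It also passes to cokernels of filtered maps which are $\C[\x]$-split injective on $\gr$. All three operations commute with $\gr$. So, once we lift a basis of $W$ to $\omega_R$ and linear forms to $\m$, the sequences \eqref{eq:AB} and \eqref{eq:syzB} arise from sequences of $R$-modules. The same is true of the two families below.

If all basis elements have degree zero, the filtration is the $\m$-adic one. Then every $R$-linear map induces a map of degree zero on $\gr$. It is therefore enough to construct our detectors for the associated graded families, using only maps of degree zero.

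For a graded $G$-module $N$, let $\tr_\omega N$ be the sum of the images of all maps $\omega\to N$ of degree zero. We use the same letter for a graded module and its sheaf on $\Proj G$. In particular, $\omega$ is the dualizing sheaf twisted by $d-1$.

\subsection{Modules from hyperplane sections}\label{sec:hyper}

\begin{lemma}\label{lem:moving}
Let $y_0,y_1,y_2$ be linear forms on a projective space, and let $\cF$ be a flat family of sheaves over an open subset $S\subseteq\Spec\C[s_1,s_2]$ which is killed by $y_0+s_1y_1+s_2y_2$. Suppose that the fibres are non-zero and have no non-zero subsheaf with finite support, and that the Koszul complex of $y_1,y_2$ on each fibre has no higher homology. Let $j$ be the least integer with $H^0(\cF_s(j))\ne0$ for general $s$, and put $\cK=H^0(\cF(j))$. After shrinking, every map of sheaves $\cF_V\to\cF_{V'}$ induces a $\Gamma$-linear map $\cK_V\to\cK_{V'}$.
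\end{lemma}

\begin{proof}
The integer $j$ exists because there are no subsheaves with finite support. The sequence
$$
0\to\cF_{V'}(j-1)\to\cF_{V'}(j)^{2}\xrightarrow{(y_1,y_2)}\cF_{V'}(j+1)
$$
is exact, and its first term has no sections. So $(y_1,y_2)$ is injective on $\cK_{V'}^2$. Let $g$ be a map of sheaves and $k\in\cK_V$. Apply $g$ to $y_0k+y_1s_1k+y_2s_2k=0$, and subtract the same relation for $gk$. We get $y_1[g,s_1]k+y_2[g,s_2]k=0$. Hence $g$ commutes with $s_1$ and $s_2$ on $\cK_V$.
\end{proof}

\begin{prop}\label{prop:hyper}
Suppose that for general $y\in G_1$ the module $\bar A/\tr_\omega\bar A$, where $\bar A=A/yA$, has Krull dimension at least two. Then $R$ is wild.
\end{prop}

\begin{proof}
The dual of $G\otimes B_0\to B$ is a $\C[\x]$-split injection $\iota:A(-1)\to\omega\otimes A_0$. Its image accounts for all basis elements of degree one. Hence
$$
X_y=\cok\big(A(-1)\xrightarrow{(y,\iota)}A\oplus(\omega\otimes A_0)\big)
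$$
is Ulrich. Take $y=y_0+s_1y_1+s_2y_2$ with general $y_i\in G_1$. The same formula over $R$ gives a family over the affine plane.

If $y$ is regular on $A$, there is an exact sequence $0\to\omega\otimes A_0\to X_y\to\bar A\to0$. Since $\Ext^1_G(\omega,\omega)=0$, every map $\omega\to\bar A$ lifts to $X_y$. Therefore
$$
X_y/\tr_\omega X_y=\bar A/\tr_\omega\bar A.
$$
Sheafify the left side and divide by the largest subsheaf with finite support. These operations are functorial. After shrinking, they yield a flat family $\cF$ of non-zero sheaves killed by $y$. For general $s$, the forms $y_1,y_2$ are general with respect to $\cF_s$, which depends only on the value of $y$ at $s$. So their Koszul complex has no higher homology, and Lemma \ref{lem:moving} provides a detector.
\end{proof}

\subsection{Cones}\label{sec:cones}

\begin{prop}\label{prop:cones}
Suppose that $G=G'[t_1,\dots,t_k]$ for a standard graded ring $G'$, and that one of the following holds:
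\begin{enumerate}
\item[(i)] $k\ge3$;
\item[(ii)] $k\ge2$ and $\Proj G'$ is a Gorenstein curve;
\item[(iii)] $k\ge1$ and $G'$ is the coordinate ring of the Veronese surface in $\PP^5$.
\end{enumerate}
Then $R$ is wild.
\end{prop}

\begin{proof}
Take $\x=(\x',t)$ with $\x'$ in $G'$. The modules $\omega,A,B$ are extended from the corresponding $G'$-modules $\omega',A',B'$. Let $u\in W$ be non-zero and put $y=t_1+\sum_{i>1}\gamma_it_i$. Push out \eqref{eq:syzB} along the map $A(-1)\otimes W^*\to A$ given by contraction with $u$ and multiplication by $y$. We obtain an Ulrich module
$$
0\to A\to E\to B\to0,\qquad E_0=A_0\oplus B_0.
$$
Letting $u$ and the $\gamma_i$ depend on two parameters $s_1,s_2$, as specified below, we get a family over $R$.

\emph{Step 1. The module structure of $E$.} Identify $G'_1/(\x')$ with $W^*$ by the multiplication into $(\omega'/\x'\omega')_1=\C$. Then $A_0$ is the space of traceless elements of $W\otimes W^*=\End(W)$. An element $a\in G_1'$ acts on $E=E_0\otimes\C[\x',t]$ by a matrix of linear forms. The part of this matrix which involves $t$ is $y\,\delta(a)$, where $\delta(a)$ kills $A_0$ and maps $B_0$ to $A_0$. We claim that
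\begin{equation}\label{eq:delta}
\delta(a)b=[\,b,\ u\otimes a\,]\qquad(a\in W^*,\ b\in\End(W)/\C).
\end{equation}
Indeed, modulo $\x'$, the sequence \eqref{eq:syzB} identifies $A_0\otimes W^*$ with $W^*\otimes B_0$. For $b=w\otimes\lambda$, the element corresponding to $a\otimes b$ is
$$
(w\otimes a)\otimes\lambda-a(w)\sum_i(w_i\otimes\lambda)\otimes w_i^*,
$$
where $w_i,w_i^*$ are dual bases. Contraction with $u$ gives $\lambda(u)\,w\otimes a-a(w)\,u\otimes\lambda$, which is \eqref{eq:delta}.

\emph{Step 2. Homomorphisms.} A map $g:E_V\to E_{V'}$ of degree zero commutes on $E_0$ with the coefficients of the $t_i$, that is, with all $\delta(a)$ and $\gamma_i\delta(a)$. An endomorphism of $W$ commuting with every $u\otimes a$ is a scalar. So the common kernel of the $\delta(a)$ is $A_0\otimes V$. Hence $g$ preserves $A\otimes V$ and induces a $G'$-linear map
$$
\beta:B'\otimes V\to B'\otimes V'.
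$$
On $B_0\otimes V$ we have $\delta(a)\beta\gamma_i=g\,\delta(a)\gamma_i=\delta(a)\gamma_i\beta$ for all $a$. Thus $\beta$ commutes with each $\gamma_i$.

In case (i), fix $u$ and take $y=t_1+s_1t_2+s_2t_3$. Then $\cK=B_0\otimes\Gamma$ is a detector.

\emph{Step 3. A canonical quotient.} Now let $u$ vary, and shrink so that it belongs to a basis of $W\otimes\Gamma$. Consider the linear maps $\rho:W\to B_0\otimes V$ for which there is $\zeta\in A_0\otimes V$ with
\begin{equation}\label{eq:rho}
\delta(a)\rho(w)=a(w)\,\zeta\qquad\text{for all }a\in W^*,\ w\in W.
\end{equation}
Let $U_V$ be the span of their images. By Step 2, $\beta(U_V)\subseteq U_{V'}$. We claim that $U_V=(W\otimes u^\perp)_V$.

If $\lambda(u)=0$ and $v\in V$, then $\rho(w)=(w\otimes\lambda)\otimes v$ satisfies \eqref{eq:rho}. Conversely, extend \eqref{eq:rho} $\Gamma$-linearly in $a$ and $w$, and evaluate both sides on $u$. This gives $a(u)\rho(w)u\equiv a(w)\zeta u$ modulo $u$. If $u,w$ are part of a basis, choose $a$ with $a(u)=1$ and $a(w)=0$. Then $\rho(w)u\equiv0$. Such $w$ span $W\otimes\Gamma$ because $c\ge2$, and the claim follows.

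Consequently, $\beta$ descends to a $G'$-linear map $N_V\to N_{V'}$, where
$$
N=B'/(\omega'\otimes u^\perp)=\omega'/G'u.
$$

\emph{Step 4. Cases (ii) and (iii).} In case (ii), the sheaf $\omega'$ is a globally generated line bundle on the curve, of degree $c-1>0$. Choose general $u_0,u_1\in W$, which have no common zero. Put $u=u_0+s_2u_1$ and $y=t_1+s_1t_2$. For general $s$, the sheaf $N$ is non-zero with finite support, and $s_2$ acts on it as the function $-u_0/u_1$. So the map of sheaves induced by $\beta$ commutes with $s_2$. It commutes with $s_1$ by Step 2. Thus $\cK=H^0(N)$ is a detector.

In case (iii), the sheaf $\omega'$ is $\cO_{\PP^2}(1)$. Put $y=t_1$ and $u=u_0+s_1u_1+s_2u_2$ for a basis $u_0,u_1,u_2$ of $W$. Then $N$ is a line bundle on the line $u=0$, and Lemma \ref{lem:moving}, applied on $\PP^2$, provides a detector.
\end{proof}

The following lemma lets us recognize cones. Let $J\subseteq G_1$ be the span of the entries of the presentation matrix of $\omega$, that is, the smallest subspace with $A_0\subseteq W\otimes J$.

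\begin{lemma}\label{lem:cone}
If $J$ is contained in a subspace of codimension $k$ in $G_1$, then $G=G'[t_1,\dots,t_k]$, where $G'$ is generated by that subspace.
\end{lemma}

\begin{proof}
Let $Q=\operatorname{Sym}G_1$. Modulo $\x$, the ideal of $G$ in $Q$ is the square of the maximal ideal in $c$ variables, so it has a linear resolution. As $c\ge2$, dualizing shows that $\omega=\cok(Q(-1)\otimes A_0\to Q\otimes W)$. This matrix involves only the variables in $J$. Hence the ideal of $G$, which is the annihilator of $\omega$, is generated by polynomials in those variables.
\end{proof}

\subsection{Proof of the theorem}\label{sec:structure}

Let $d\ge4$, and suppose that Proposition \ref{prop:hyper} does not apply. We show that Proposition \ref{prop:cones} does.

Choose a general flag of linear sections
$$
C=Z_1\subset Z_2\subset\dots\subset Z_{d-1}=\Proj G,\qquad\dim Z_i=i,
$$
with coordinate rings $G^{[i]}$. By assumption, the maps $\omega\to A$ of degree zero over $G^{[d-2]}$ generate the sheaf $A$ outside a finite subset of $Z_{d-2}$. Since $d-2\ge2$, we have:
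\begin{itemize}
\item[$(*)$] these maps generate $A$ at every point of $C$, and at all but finitely many points of $Z_2$.
\end{itemize}

\medskip\noindent\emph{Step 1. We may assume that $C$ is Gorenstein.}
Suppose that $C$ is not Gorenstein at $p$. By $(*)$, the stalk $A_p$ is a quotient of copies of $\omega_p$, so it has no free summand. Thus $\cO_{C,p}\otimes W\to\omega_p$ is a minimal cover, and all forms in $J$ vanish at $p$. So the linear space defined by $J$ meets a general linear space of codimension $d-2$. This forces $J$ to have codimension at least $d-1\ge3$ in $G_1$. By Lemma \ref{lem:cone}, we are in case (i).

From now on $C$ is Gorenstein, so $\omega$ is generically invertible on every $Z_i$. Let $T^{[i]}$ be the space of maps $\omega\to G^{[i]}(1)$ of degree zero. There is no non-zero map $\omega\to G^{[i]}$ of degree zero, as it would split off a free summand. Hence the restrictions $T^{[i+1]}\to T^{[i]}$ are injective. By \eqref{eq:AB}, the maps $\omega\to A$ of degree zero over $G^{[i]}$ form the space
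\begin{equation}\label{eq:H}
H^{[i]}=\ker\big(W\otimes T^{[i]}\to G^{[i]}_1\big),\qquad w\otimes\theta\mapsto\theta(w).
\end{equation}
Where $\omega$ is invertible, put
$$
L=\omega^{-1}(1),\qquad M=A\otimes\omega^{-1}=\ker\big(W\otimes L\to\cO(1)\big).
$$
Thus $M$ is a subbundle of $W\otimes L$ of rank $c-1$.

\medskip\noindent\emph{Step 2. The map $T^{[d-2]}\to T^{[1]}$ is bijective, and both spaces have dimension three.}
On $C$ we have $H^0(\cO)=\C$, $H^1(\cO)=0$ and $H^0(\omega)=W$. The bundles $\cO(1)$, $\omega$, $L$, $M$ have degrees $c+1$, $c-1$, $2$, $c-1$.

By $(*)$, $M|_C$ is generated by $H^{[d-2]}\subseteq W\otimes T^{[d-2]}$. So $T^{[d-2]}$ generates $L|_C$. It follows that $H^1(C,L)=0$ and $\dim T^{[1]}=h^0(C,L)=3$. Since $L|_C$ and $M|_C$ are non-trivial, we also have $\dim T^{[d-2]}\ge2$ and $\dim H^{[d-2]}\ge c$.

Suppose that $\dim T^{[d-2]}=2$. The Koszul sequence
$$
0\to\omega\otimes L^{-1}\to\omega\otimes T^{[d-2]}\to\cO(1)\to0
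$$
on $C$ embeds $H^{[d-2]}$ into $H^0(C,\omega\otimes L^{-1})$. Multiplication by a general section of $L$ identifies the latter with the elements of $W$ vanishing on a non-empty divisor. This is a proper subspace, since $W$ generates $\omega$. So $\dim H^{[d-2]}<c$, a contradiction.

\medskip\noindent\emph{Step 3. The map $T^{[d-1]}\to T^{[1]}$ is bijective.}
Let $y,y'\in G_1$ be general, and let $\partial:W^*\otimes G\to A_0^*\otimes G(1)$ be the transpose of the presentation matrix of $\omega$. A linear map $\omega\to G/(y,y')$ is represented by some $\theta\in W^*\otimes G_1$ with $\partial\theta=y\alpha+y'\alpha'$. By Step 2, it lifts to $G/(y'-\nu y)$ for general $\nu\in\C$, say to $\theta-y\theta_\nu$ with $\theta_\nu\in W^*$. Since $y$ is regular modulo $y'-\nu y$, we get
\begin{equation}\label{eq:pencil}
\alpha+\nu\alpha'\equiv\partial\theta_\nu\pmod{y'-\nu y}.
\end{equation}
Two values of $\nu$ show that $\alpha$ and $\alpha'$ lie in $\partial W^*$ modulo $(y,y')$. After changing $\theta$ by an element of $yW^*+y'W^*$, we may assume that they vanish modulo $(y,y')$. Then $\theta_\nu=0$, because $\partial$ is injective on $W^*$ modulo $(y,y')$.

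Now $\partial\theta$ is a quadratic form in $y,y'$ with coefficients in $A_0^*$. By \eqref{eq:pencil}, it vanishes modulo $y'-\nu y$ for infinitely many $\nu$. Hence $\partial\theta=0$. So $T^{[d-1]}\to T^{[d-3]}$ is surjective, which proves the claim.

We identify all the spaces $T^{[i]}$ with one three-dimensional space $T$, and let $\mathfrak t\subseteq G_1$ be the image of $W\otimes T$.

\medskip\noindent\emph{Step 4. Over $G^{[1]}$ we have $\tr_\omega A=A$, and $\mathfrak t$ maps onto $G_1^{[1]}$.}
On $C$, the sheaf $A(-1)$ has no cohomology and $M$ is globally generated. So $H^1(M\otimes A(-1))=0$. Tensoring the first sequence of \eqref{eq:AB} with $M$, we see that $H^0(M)\otimes W\to H^0(M\otimes\omega)=A_0$ is surjective. Thus $\tr_\omega A=A$.

By \eqref{eq:H}, the image of $J$ in $G_1^{[1]}$ is then contained in that of $\mathfrak t$. The image of $J$ is all of $G_1^{[1]}$. Otherwise its forms would have a common zero, at which $\omega$ would need $c\ge2$ generators.

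We can therefore write $\dim\mathfrak t=c+1+r$ with $1\le r\le d-1$. As the sections are general, $\mathfrak t\to G_1^{[i]}$ is surjective for $i\le r$ and injective for $i\ge r$. So $H^{[d-1]}=H^{[r]}$ by \eqref{eq:H}. If $\tr_\omega A=A$ holds over $G^{[r]}$, it thus holds over $G$, and then $J\subseteq\mathfrak t$. By Lemma \ref{lem:cone}, we conclude:
\begin{equation}\label{eq:conclusion}
\tr_\omega A=A\ \text{ over }G^{[r]}\quad\Longrightarrow\quad G\cong G^{[r]}[t_1,\dots,t_{d-1-r}].
\end{equation}
If $r=1$, this puts us in case (ii).

\medskip\noindent\emph{Step 5. If $r\ge2$, then $Z_2$ is the Veronese surface.}
For $i\le r$, the images of the maps in $T$ generate the irrelevant ideal of $G^{[i]}$. So $\omega$ is invertible on $Z_i$ and $T$ generates $L$. The sections $W$ and $T$ embed $Z_2$ into $\PP^{c-1}\times\PP^2$, and the bilinear forms in $H^{[2]}$ vanish on it.

Let $f:Z_2\to\PP^2$ be the second projection, and let $p$ be a point at which $H^{[2]}$ generates $M$. Evaluating $H^{[2]}\subseteq W\otimes T$ at $f(p)$ gives $c-1$ independent linear forms on $\PP^{c-1}$. Hence the fibre of $f$ through $p$ is a single reduced point. By $(*)$, this holds for all but finitely many $p$. So $f$ is finite, and it is flat of degree one because $Z_2$ is Cohen-Macaulay. Thus $Z_2\cong\PP^2$ with $L=\cO_{\PP^2}(1)$.

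Since $\deg L|_C=2$, the hyperplane bundle is $L^2$. So $G^{[2]}$ is the Veronese ring, $\omega\cong L$, $c=3$ and $A=\Omega_{\PP^2}(3)$. The multiplication $H^0(\Omega_{\PP^2}(2))\otimes W\to H^0(\Omega_{\PP^2}(3))$ is surjective, being a non-zero equivariant map to an irreducible $\mathrm{SL}_3$-module. Hence $\tr_\omega A=A$ over $G^{[2]}$. If $r=2$, then \eqref{eq:conclusion} puts us in case (iii).

\medskip\noindent\emph{Step 6. The case $r\ge3$ does not occur.}
On the threefold $Z_3$, both $L$ and $\omega$ would be line bundles generated by three sections, so $L^3=\omega^3=0$. The hyperplane class is $h=L+\omega$, and Step 5 gives $L^2h=\omega^2h=L\omega h=1$. But then
$$
1=L\omega h=L^2\omega+L\omega^2=L^2h+\omega^2h=2.
$$
This completes the proof of Theorem \ref{thm:min}. \qed

\section{Matrix Factorizations of Double Points}\label{sec:double}

In this section we prove Proposition \ref{prop:double}. Koszul factorizations are also the basis of the wild families in \cite{CL}. Proposition \ref{prop:criterion} allows us to include any number of squares.

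\begin{proof}[Proof of Proposition \ref{prop:double}]
Let $g_3$ be the cubic part of $g$. By assumption, its zero set in $\PP^{r-1}$ has dimension at least two. Choose a smooth affine open subset $S=\Spec\Gamma$ of one of its reduced components, on which we may assume $y_r\ne0$. Let $p_i=y_i/y_r\in\Gamma$ and $l_i=y_i-p_iy_r$ for $i<r$. Since $g_3$ vanishes on $S$, we can write
$$
g=\sum_{i<r}l_ig_i'+y_r^2h\qquad\text{with }g_i',h\in(y)^2\,\Gamma[[y]].
$$
Consider the exterior algebra over $\Gamma[[y,w]]$ on generators $\theta_1,\dots,\theta_r,\zeta_1,\dots,\zeta_q$, with contractions $\iota_i$ and $\iota_j'$ dual to $\theta_i$ and $\zeta_j$. The odd operator
$$
\Delta=\sum_{i<r}(l_i\iota_i+g_i'\theta_i)+y_r^2\iota_r+h\theta_r+\sum_jw_j(\iota_j'+\zeta_j)
$$
has square $g+\sum w_j^2$. Its cokernel on the even part is a family $\cM$.

A map $\cM_V\to\cM_{V'}$ lifts to an even map commuting with $\Delta$. The constant term $\phi$ of this lift commutes with the coefficients of $y_1,\dots,y_r$ in $\Delta$, that is, with $\iota_1,\dots,\iota_{r-1}$ and $\sum_{j<r}p_j\iota_j$. Let $\cK\subseteq\cM/\m\cM$ be the even part of $\bigcap_{i<r}\ker\iota_i$. It is a non-zero free $\Gamma$-module, and $\phi(\cK_V)\subseteq\cK_{V'}$. For $k\in\cK_V$ and $i<r$, we have
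$$
\phi(p_ik)=\phi\Big(\sum_{j<r}p_j\iota_j(\theta_ik)\Big)=\sum_{j<r}p_j\iota_j\phi(\theta_ik)=\sum_{j<r}p_j\phi(\iota_j\theta_ik)=p_i\phi(k).
$$
The $p_i$ include local coordinates at each point of $S$. So $\cK$ is a detector.
\end{proof}

\section{Applications}

\subsection{Tame isolated singularities}
For isolated singularities we use tameness in the sense of \cite{DGK}: the indecomposable modules of each rank lie in finitely many families with at most one parameter. The hypersurface $T_{pqr}$ is the isolated singularity \eqref{eq:susp} with
$$
g=y_1^p+y_2^q+y_3^r+\lambda y_1y_2y_3,\qquad\tfrac1p+\tfrac1q+\tfrac1r\le1,\quad\lambda\ne0.
$$

\begin{cor}\label{cor:isolated}
An isolated Cohen-Macaulay singularity of dimension at least four is tame if and only if it is regular, a simple hypersurface or a hypersurface $T_{pqr}$.
\end{cor}

\begin{proof}
The listed rings are tame by \cite{Kn,DGK}. Conversely, a tame ring is not wild, so it has the form \eqref{eq:susp}, and $g=0$ is an isolated surface singularity. By \cite{Kn}, each indecomposable maximal Cohen-Macaulay module $M$ over this surface is a direct summand of the reduction modulo $(w)$ of an indecomposable $R$-module, whose rank is bounded in terms of that of $M$. So the indecomposable modules on the surface also depend on at most one parameter.

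By \cite{FR}, a normal Gorenstein surface singularity which is not log canonical has families of indecomposable modules of arbitrarily large dimension. Hence $g=0$ is log canonical. The log canonical isolated surface singularities in $\C^3$ are the simple ones and the $T_{pqr}$.
\end{proof}

\subsection{Rings with few indecomposable modules}

\begin{cor}\label{cor:small}
Let $d\ge4$. If $\CM(R)$ has only countably many indecomposable objects, or if their multiplicities are bounded, then $R$ is a hypersurface.
\end{cor}

\begin{proof}
A wild ring has uncountably many indecomposable maximal Cohen-Macaulay modules, and their multiplicities are unbounded. Now apply Theorem \ref{thm:main}.
\end{proof}

The hypersurfaces of finite or countable type are the regular ring, the simple singularities, $A_\infty$ and $D_\infty$ \cite{Kn,BGS}. See \cite{LW} for the history of these classification problems.

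\appendix

\section{Generic Base Change}\label{sec:app}

We record the standard facts used when shrinking the base.

\begin{lemma}
Let $\mathcal C$ be a finitely generated $R_\Gamma$-module. After shrinking $S$, the module $\mathcal C$ is $\Gamma$-flat and has a free resolution whose differentials have entries in $\m R_\Gamma$ up to any prescribed degree. A $\Gamma$-flat module with maximal Cohen-Macaulay fibres is a family.
\end{lemma}

\begin{proof}
The module $\gr_\m\mathcal C$ is finitely generated over $(\gr_\m R)\otimes\Gamma$. By generic freeness \cite[Theorem 24.1]{Ma}, we can make all its graded pieces free over $\Gamma$. Then all $\mathcal C/\m^j\mathcal C$ are flat, and so is $\mathcal C$ by the local criterion \cite[Theorem 22.3]{Ma}. To get the resolution, lift a basis of $\mathcal C/\m\mathcal C$ and repeat with the kernel. The last assertion is the fibrewise criterion for flatness over $\Gamma[[\x]]$, all of whose maximal ideals contain $\x$.
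\end{proof}

Applying the lemma to the source, target and cokernel of a map, we can make its kernel and image commute with $-\otimes_\Gamma V$ for all $V$ at once. Using a finite presentation of the first argument, we get the same for $\Hom$. The corresponding statements hold for graded modules over $G\otimes\Gamma$, and for cohomology of coherent sheaves on a projective space over $S$, by the usual generic flatness and base change theorems. They also hold for the largest subsheaf with finite support, because having no such subsheaf is an open condition in a flat projective family.

\begin{thebibliography}{CJKR}

\bibitem[AB]{AB} M. Auslander and R.-O. Buchweitz, \emph{The homological theory of maximal Cohen-Macaulay approximations}, M\'em. Soc. Math. France 38 (1989).

\bibitem[AR]{AR} M. Auslander and I. Reiten, \emph{The Cohen-Macaulay type of Cohen-Macaulay rings}, Adv. Math. 73 (1989).

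\bibitem[Bo]{Bo} V. V. Bondarenko, \emph{On classification of CM modules over hypersurface singularities}, 2007.

\bibitem[BGS]{BGS} R.-O. Buchweitz, G.-M. Greuel and F.-O. Schreyer, \emph{Cohen-Macaulay modules on hypersurface singularities II}, Invent. Math. 88 (1987).

\bibitem[BD]{BD} I. Burban and Yu. Drozd, \emph{Maximal Cohen-Macaulay modules over non-isolated surface singularities and matrix problems}, Mem. Amer. Math. Soc. 248 (2017), no. 1178.

\bibitem[CJKR]{CJKR} C.-H. Cho, W. Jeong, K. Kim and K. Rho, \emph{Homological mirror symmetry of indecomposable Cohen-Macaulay modules for some degenerate cusp singularities}, arXiv:2205.02469.

\bibitem[CR]{CR} C.-H. Cho and K. Rho, \emph{Canonical form of matrix factorizations from Fukaya category of surface}, arXiv preprint, June 2024.

\bibitem[CL]{CL} A. Crabbe and G. J. Leuschke, \emph{Wild hypersurfaces}, J. Pure Appl. Algebra 215 (2011).

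\bibitem[Dr72]{Dr72} Yu. Drozd, \emph{Representations of commutative algebras}, Funct. Anal. Appl. 6 (1972).

\bibitem[Dr03]{Dr03} Yu. Drozd, \emph{Vector bundles and Cohen-Macaulay modules}, arXiv:math/0310368.

\bibitem[DGK]{DGK} Yu. Drozd, G.-M. Greuel and I. Kashuba, \emph{On Cohen-Macaulay modules on surface singularities}, Mosc. Math. J. 3 (2003).

\bibitem[DT]{DT} Yu. Drozd and O. Tovpyha, \emph{Graded Cohen-Macaulay rings of wild Cohen-Macaulay type}, J. Pure Appl. Algebra 218 (2014).

\bibitem[EH]{EH} D. Eisenbud and J. Herzog, \emph{The classification of homogeneous Cohen-Macaulay rings of finite representation type}, Math. Ann. 280 (1988).

\bibitem[FM]{FM} D. Faenzi and F. Malaspina, \emph{Surfaces of minimal degree of tame representation type and mutations of Cohen-Macaulay modules}, Adv. Math. 310 (2017).

\bibitem[FP]{FP} D. Faenzi and J. Pons-Llopis, \emph{The Cohen-Macaulay representation type of projective arithmetically Cohen-Macaulay varieties}, \'Epijournal G\'eom. Alg\'ebrique 5 (2021), Art. 8.

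\bibitem[FR]{FR} J. Fern\'andez de Bobadilla and A. Romano-Vel\'azquez, \emph{Reflexive modules on normal Gorenstein Stein surfaces, their deformations and moduli}, arXiv:1812.06543.

\bibitem[He]{He} J. Herzog, \emph{Ringe mit nur endlich vielen Isomorphieklassen von maximalen, unzerlegbaren Cohen-Macaulay-Moduln}, Math. Ann. 233 (1978).

\bibitem[HHS]{HHS} J. Herzog, T. Hibi and D. Stamate, \emph{The trace of the canonical module}, Israel J. Math. 233 (2019).

\bibitem[Ka]{Ka} C. Kahn, \emph{Reflexive modules on minimally elliptic singularities}, Math. Ann. 285 (1989).

\bibitem[Kn]{Kn} H. Kn\"orrer, \emph{Cohen-Macaulay modules on hypersurface singularities I}, Invent. Math. 88 (1987).

\bibitem[LW]{LW} G. J. Leuschke and R. Wiegand, \emph{Cohen-Macaulay representations}, Math. Surveys Monogr. 181, Amer. Math. Soc., 2012.

\bibitem[Li]{Li} J. Lipman, \emph{Stable ideals and Arf rings}, Amer. J. Math. 93 (1971).

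\bibitem[Ma]{Ma} H. Matsumura, \emph{Commutative ring theory}, Cambridge Univ. Press, 1986.

\bibitem[Sa]{Sa} J. Sally, \emph{On the associated graded ring of a local Cohen-Macaulay ring}, J. Math. Kyoto Univ. 17 (1977).

\end{thebibliography}

\end{document}
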